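\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\gdim}{gdim}

\title{Parabolic Kazhdan-Lusztig polynomials\\ for arbitrary Coxeter systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
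\begin{document}
\maketitle

\begin{abstract}
We express Deodhar's spherical parabolic Kazhdan-Lusztig polynomials and their inverses through stalks and resolutions of graded modules, for every Coxeter system and every standard parabolic subgroup, finite or not. We deduce that all four families of parabolic Kazhdan-Lusztig polynomials always have non-negative coefficients.
\end{abstract}

\section{Introduction}

Let $(W,S)$ be a Coxeter system, with Kazhdan-Lusztig polynomials $P_{y,w}$ and inverse polynomials $Q_{y,w}$ \cite{KL1}. For Weyl groups their coefficients are invariants of the intersection cohomology of Schubert varieties \cite{KL2}. For general $W$, Elias-Williamson~\cite{EW1} proved that the coefficients are non-negative, using Soergel bimodules in place of the varieties.

Let $J\subset S$, set $W_J=\langle J\rangle$, and let $W^J$ be the set of minimal representatives of $W/W_J$. Deodhar~\cite{D} attached to $y,w\in W^J$ a spherical polynomial $P^{J,q}_{y,w}$ and an anti-spherical polynomial $P^{J,-1}_{y,w}$. With their inverses $Q^{J,q}_{y,w}$ and $Q^{J,-1}_{y,w}$ they form four families. Our notation is that of \cite{KT}, and a third subscript $k$ denotes the coefficient of $q^k$.

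\begin{theorem}[Kashiwara-Tanisaki {\cite[\S5]{KT}}]\label{thm:KT}
Let $W$ be the Weyl group of a symmetrizable Kac-Moody Lie algebra, and let $Y_w$ $(w\in W^J)$ be the finite-dimensional Schubert cells of the partial flag variety.
\begin{itemize}
\item[\rm(i)] The stalk along $Y_y$ of the intersection complex of $\overline{Y_w}$ has dimension $P^{J,q}_{y,w,k}$ in degree $2k-\ell(w)$, and vanishes in the other degrees.
\item[\rm(ii)] The composition multiplicities of the constant Hodge module on $Y_w$, extended by zero, are the numbers $Q^{J,q}_{y,w,k}$.
\end{itemize}
\end{theorem}

The same paper treats $P^{J,-1}$ and $Q^{J,-1}$ by finite-codimensional Schubert varieties, leaving aside the construction of the ambient scheme when $W_J$ is infinite.

For general Coxeter systems the following is known. The polynomials $Q^{J,-1}_{y,w}=Q_{y,w}$ are non-negative by \cite{EW1}, and the $P^{J,-1}_{y,w}$ are non-negative by Libedinsky-Williamson~\cite{LW}. If $W_J$ is \emph{finite}, the $P^{J,q}_{y,w}$ are ordinary Kazhdan-Lusztig polynomials of maximal coset representatives, and Patimo~\cite{Pa} proved the non-negativity of $Q^{J,q}_{y,w}$ and developed the Hodge theory of singular Soergel bimodules. If $W_J$ is infinite there are no maximal representatives. The non-negativity of $P^{J,q}_{y,w}$ in this case is anticipated in \cite[\S1.1]{LW}. As far as we know, outside the Kac-Moody setting it has remained open, as has that of $Q^{J,q}_{y,w}$.

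We prove a counterpart of Theorem~\ref{thm:KT} with no condition on the Coxeter matrix or on $J$. We may assume that $S$ is finite. Let $R=\Sym(V)$ be the polynomial ring of \S\ref{sec:soergel}, and let $\lambda\in V$ be a dominant weight with stabilizer $W_J$. For $w\in W^J$ we regard the indecomposable Soergel bimodule $B_w$ as a graded $R[z]$-module, where $z$ is right multiplication by $\lambda$. Over the fraction field of $R$ the operator $z$ is diagonalizable, with eigenvalues among the $y\lambda$ $(y\in W^J)$. Let $L_w$ be the indecomposable summand in which $w\lambda$ occurs. Its \emph{stalk} $L_w^y$ is its projection to the $y\lambda$-eigenspace. We write $M\sh{k}$ for $M$ with all degrees raised by $k$.

\begin{theorem}\label{thm:A}
Let $J\subset S$ be arbitrary and let $w\in W^J$.
\begin{itemize}
\item[\rm(i)] For $y\in W^J$ we have
$L_w^y\cong\bigoplus_kR\sh{2k-\ell(w)}^{\oplus P^{J,q}_{y,w,k}}$.
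\item[\rm(ii)] There is an exact sequence
\[
0\to F_{\ell(w)}\to\cdots\to F_0\to \bigl(R[z]/(z-w\lambda)\bigr)\sh{-\ell(w)}\to0
\]
in which $F_i$ is the sum of the modules $L_y\sh{i}^{\oplus Q^{J,q}_{y,w,k}}$ over all $(y,k)$ with $\ell(w)-\ell(y)-2k=i$.
\item[\rm(iii)] The operator $z$ on $\BR\otimes_RL_w$ satisfies the hard Lefschetz theorem, and the Hodge-Riemann relations for a suitable invariant form.
\end{itemize}
\end{theorem}

The four families are special cases of two larger ones. For $J\subset K\subset S$ let $P^{J,K}_{y,w}$ and $Q^{J,K}_{y,w}$ be the polynomials which compare the Kazhdan-Lusztig basis of the spherical module of $(W,J)$ with the basis induced from the Kazhdan-Lusztig basis for $(W_K,J)$; see \eqref{eq:hybrid}.

\begin{theorem}\label{thm:B}
Let $(W,S)$ be any Coxeter system and let $J\subset S$.
\begin{itemize}
\item[\rm(i)] For $J\subset K\subset S$ the polynomials $P^{J,K}_{y,w}$ and $Q^{J,K}_{y,w}$ have non-negative coefficients. In particular, so do $P^{J,a}_{y,w}$ and $Q^{J,a}_{y,w}$ for $a\in\{q,-1\}$.
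\item[\rm(ii)] If $y\le y'\le w$ in $W^J$, then $P^{J,q}_{y,w}-P^{J,q}_{y',w}$ has non-negative coefficients.
\item[\rm(iii)] Expand a product $C_xC^{J,q}_w$, or the image of $C^{I,q}_x$ for some $I\subset J$, in the Kazhdan-Lusztig basis $\{C^{J,q}_y\}$. Then each coefficient is a non-negative, symmetric and unimodal polynomial in $q$.
\end{itemize}
\end{theorem}

For $J=\emptyset$ these statements are known. The positivity of $P^{\emptyset,K}$ is due to Grojnowski-Haiman~\cite{GH} in the Kac-Moody case and to Xie-Zhou~\cite{XZ} in general, and that of $Q^{\emptyset,K}$ to Gan-Xie-Zhou~\cite{GXZ}. For (ii) see Braden-MacPherson~\cite{BM} and Plaza~\cite{Pl}, and for (iii) see Elias-Williamson~\cite{EW2}. Categorifications of the spherical module related to ours appear in Williamson~\cite{W} and Lanini~\cite{L}.

Besides \cite{EW1}, our main tool is the decomposition theorem of Amini-Huh-Larson~\cite{AHL}. It concerns finite-dimensional modules, and the obvious one, $\BR\otimes_RL_w$, is usually decomposable over $\BR[z]$. We use instead the reduction of $L_w$ modulo a deep ideal of $R$, which stays indecomposable. This imitates the approximation of a classifying space by projective spaces. The key point, Lemma~\ref{lem:key}, is that this reduction is a summand of a Soergel module of a \emph{larger} Coxeter group, on which generators of $R[z]$ act as dominant weights. The argument is algebraic, and we do not construct the scheme left aside in \cite{KT}.

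\section{Kazhdan-Lusztig polynomials}

Set $q=v^{-2}$. Let $H$ be the Hecke algebra of $W$ over $\BZ[v,v^{-1}]$, with basis $\{T_x\}$, relations $(T_s+1)(T_s-q)=0$, and involution $\overline v=v^{-1}$, $\overline{T_x}=T_{x^{-1}}^{-1}$. For $a\in\{q,-1\}$ let $H^{J,a}$ be the left module induced from the character $T_s\mapsto a$ $(s\in J)$. The projection $\varphi^{J,a}:H\to H^{J,a}$ transports the involution to $H^{J,a}$, and the $T^{J,a}_y=\varphi^{J,a}(T_y)$ with $y\in W^J$ form a basis.

\begin{proposition}[Kazhdan-Lusztig \cite{KL1}, Deodhar \cite{D}]\label{prop:KL}
For $w\in W^J$ there is a unique $C^{J,a}_w=\sum_yP^{J,a}_{y,w}T^{J,a}_y$ such that $v^{\ell(w)}C^{J,a}_w$ is bar-invariant, $P^{J,a}_{w,w}=1$, and $v^{\ell(w)-\ell(y)}P^{J,a}_{y,w}\in v\BZ[v]$ for $y\ne w$. The $P^{J,a}_{y,w}$ lie in $\BZ[q]$ and vanish unless $y\le w$.
\end{proposition}

The inverse polynomials are defined by
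$T^{J,a}_w=\sum_y(-1)^{\ell(w)-\ell(y)}Q^{J,a}_{y,w}C^{J,a}_y$.
Superscripts are dropped when $J=\emptyset$. We write $\varphi=\varphi^{J,q}$ and
\[
H_x=v^{\ell(x)}T_x,\quad b_x=v^{\ell(x)}C_x,\quad
m_y=v^{\ell(y)}T^{J,q}_y,\quad c_y=v^{\ell(y)}C^{J,q}_y .
\]
Then $b_s=H_s+v$, and
\begin{equation}\label{eq:action}
b_sm_y=\begin{cases}
m_{sy}+vm_y&\text{if }y<sy\in W^J,\\
m_{sy}+v^{-1}m_y&\text{if }sy<y,\\
(v+v^{-1})m_y&\text{if }sy\notin W^J.
\end{cases}
\end{equation}
In the last case $sy=yt$ for some $t\in J$. By \eqref{eq:action}, $b_s$ is self-adjoint for the bilinear form given by $(m_y,m_{y'})=\delta_{y,y'}$.

Put $\epsilon=0$ in the first case of \eqref{eq:action} and $\epsilon=1$ in the others. Then $b_sc_y-\epsilon(v+v^{-1})c_y$ is bar-invariant and lies in $\sum\BZ[v]m_{y'}=\sum\BZ[v]c_{y'}$. Hence
\begin{equation}\label{eq:bc}
b_sc_y\in\epsilon(v+v^{-1})c_y+\textstyle\sum_{y'}\BZ c_{y'}.
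\end{equation}

Let $J\subset K\subset S$. Each $w\in W^J$ factors uniquely as $w=xu$ with $x\in W^K$ and $u\in W_K\cap W^J$, and all such products lie in $W^J$. The elements $E_w=T_xC^{J,q}_u$ form a basis of $H^{J,q}$, unitriangular over $\BZ[q]$ with respect to $\{T^{J,q}_y\}$. Define $P^{J,K}_{y,w},Q^{J,K}_{y,w}\in\BZ[q]$ by
\begin{equation}\label{eq:hybrid}
C^{J,q}_w=\sum_yP^{J,K}_{y,w}E_y,\qquad
E_w=\sum_y(-1)^{\ell(w)-\ell(y)}Q^{J,K}_{y,w}C^{J,q}_y .
\end{equation}
Recall that $\varphi^{K,-1}(C_w)$ equals $C^{K,-1}_w$ for $w\in W^K$ and is zero otherwise (see \cite{D}). Therefore, for $y,w\in W^K$,
\begin{equation}\label{eq:four}
\begin{aligned}
P^{K,q}_{y,w}&=P^{K,K}_{y,w},&\qquad Q^{K,q}_{y,w}&=Q^{K,K}_{y,w},\\
P^{K,-1}_{y,w}&=P^{\emptyset,K}_{y,w},& Q^{K,-1}_{y,w}&=Q^{\emptyset,K}_{y,w}.
\end{aligned}
\end{equation}

All these bases are compatible with passing to a standard parabolic subgroup $W_{S'}$ and intersecting $J$ and $K$ with $S'$. So it suffices to prove Theorem~\ref{thm:B} for finite $S$, and we assume from now on that $S$ is finite.

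\section{Soergel bimodules and Lefschetz modules}\label{sec:soergel}

A \emph{realization} is a finite-dimensional real vector space $V$ with linearly independent $\alpha_s\in V$ and linearly independent $\alpha_s^\vee\in V^*$ $(s\in S)$ such that $\alpha_s^\vee(\alpha_t)=-2\cos(\pi/m_{st})$. Here $m_{st}$ is the order of $st$. The group $W$ acts by $s(\nu)=\nu-\alpha_s^\vee(\nu)\alpha_s$. We call $\nu$ dominant (resp.\ strictly dominant) if all $\alpha_s^\vee(\nu)$ are non-negative (resp.\ positive). In \cite{EW1} the dimension of $V$ is taken minimal. Any realization is the sum of a minimal one and a trivial representation, and adding a trivial summand merely extends the scalars of Soergel bimodules. So the results below hold for every realization.

Set $r=\dim V$ and $R=\Sym(V)$, with $V$ in degree $2$. Let $\BF$ be the fraction field of $R$. We write $\gdim M=\sum_i(\dim M^i)v^i$, and $\grk M=\gdim(\BR\otimes_RM)$ if $M$ is a graded free $R$-module.

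For $x\in W$ let $R_x$ be the left module $R$ on which $f\in R$ acts from the right as $x(f)$. Set $B_s=R\otimes_{R^s}R\sh{-1}$. We denote tensor products over $R$ by juxtaposition. We have $B_sR_s\cong B_s$ and an exact sequence
\begin{equation}\label{eq:ses}
0\to R\sh{1}\to B_s\to R_s\sh{-1}\to0,
\end{equation}
which splits as a sequence of right modules. The products $B_{s_1}\cdots B_{s_n}$ are the Bott-Samelson bimodules. The summands of finite sums of their shifts are the Soergel bimodules. Bott-Samelson bimodules are self-dual for the graded dual $D$ with respect to the left $R$-action.

Let $\CF$ be the class of graded bimodules $B$ with a finite increasing filtration whose $i$-th subquotient is a finite direct sum of bimodules $R_x\sh{k}$ with $\ell(x)=i$. We let $\ch B\in H$ be the sum of $v^{k+\ell(x)}H_x$ over all these $R_x\sh{k}$. Such a $B$ is free as a left module, and $\BF\otimes_RB$ is the direct sum over $x\in W$ of the subspaces on which each $f\in R$ acts from the right as $x(f)$. For $\Omega\subset W$ let $\Gamma_\Omega B$ be the set of elements whose components outside $\Omega$ vanish. The same notation applies to subbimodules of $B$. We call $\Omega$ a \emph{lower set} if $x'\le x\in\Omega$ implies $x'\in\Omega$.

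\begin{proposition}[Soergel {\cite[Proposition 5.9, Lemma 6.3]{S}}]\label{prop:S}
Let $B\in\CF$.
\begin{itemize}
\item[\rm(i)] If $\Omega'\subset\Omega$ are lower sets, then $\Gamma_\Omega B/\Gamma_{\Omega'}B\in\CF$. Its character consists of the terms of $\ch B$ indexed by $\Omega\setminus\Omega'$.
\item[\rm(ii)] $B_sB$ and $BB_s$ lie in $\CF$, with characters $b_s\ch B$ and $(\ch B)b_s$.
\end{itemize}
\end{proposition}

Let $U$ be a finite-dimensional real vector space, placed in degree $2$, and let $\CA\subset U$ be a non-empty open convex cone. Let $G$ be a finite-dimensional graded $\Sym(U)$-module whose degrees all have the same parity. We call $G$ a \emph{Lefschetz module} for $\CA$, with center $d$, if it carries a non-degenerate symmetric form $\beta$ with the following properties. The elements of $U$ are self-adjoint, and $\beta(G^i,G^j)=0$ unless $i+j=2d$. Moreover, for all $\eta\in\CA$ and $i\ge0$:
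\begin{itemize}
\item $\eta^i:G^{d-i}\to G^{d+i}$ is bijective (hard Lefschetz);
\item $\beta(g,\eta^ig')$ is definite on $G^{d-i}\cap\Ker\eta^{i+1}$, of sign $(-1)^{(d-i-i_0)/2}$, where $i_0$ is the lowest degree of $G$ (Hodge-Riemann).
\end{itemize}

\begin{proposition}[Soergel \cite{S}, Elias-Williamson \cite{EW1}]\label{prop:EW}
Up to shift, the indecomposable Soergel bimodules are self-dual objects $B_x\in\CF$ $(x\in W)$ with $\ch B_x=b_x$. Under the right action of $V$, the space $\BR\otimes_RB_x$ is a Lefschetz module for the cone of strictly dominant weights.
\end{proposition}

\begin{proposition}[Amini-Huh-Larson {\cite[Theorems 1.2--1.5]{AHL}}]\label{prop:AHL}
Let $G$ be a Lefschetz module for $\CA\subset U$. Let $U'\subset U$ be a subspace spanned by elements of the closure $\overline\CA$, and let $\CA'$ be the interior of $\overline\CA\cap U'$ in $U'$. Let $G'$ be an indecomposable summand of the graded $\Sym(U')$-module $G$.
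\begin{itemize}
\item[\rm(i)] $G'$ has no non-zero endomorphisms of negative degree, and its endomorphisms of degree $0$ form a division algebra.
\item[\rm(ii)] $G'$ is a Lefschetz module for $\CA'$.
\end{itemize}
\end{proposition}

To match the conventions of \cite{AHL}, shift and halve the degrees, and truncate $\Sym(U)$ in a high degree. The following descent lemma is needed only for Theorem~\ref{thm:A}~(iii).

\begin{proposition}[Cattani-Kaplan-Schmid \cite{CKS}; see {\cite[\S3]{C}}]\label{prop:descent}
If $G$ is a Lefschetz module for $\CA$ and $\xi\in\overline\CA$, then so is $G/\Ker\xi$.
\end{proposition}

\section{Parabolic Soergel modules}

Fix $J\subset S$ and $\lambda\in V$ with $\alpha_s^\vee(\lambda)=0$ for $s\in J$ and $\alpha_s^\vee(\lambda)>0$ for $s\notin J$. The stabilizer of $\lambda$ is $W_J$. We work with graded $R[z]$-modules, where $\deg z=2$. We write $\Hom^k$ for the $R[z]$-linear maps of degree $k$, and $\Hom^\bullet=\bigoplus_k\Hom^k$.

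For a bimodule $B$ let $\pi_*B$ be the left module $B$, with $z$ acting as right multiplication by $\lambda$. Bimodules act on $R[z]$-modules by tensor product, and $\pi_*(BB')=B\,\pi_*B'$. Since $\Hom_{R^s}(R,M)\cong R\otimes_{R^s}M\sh{-2}$, there is a natural isomorphism of graded vector spaces
\begin{equation}\label{eq:adj}
\Hom^\bullet(B_sM,M')\cong\Hom^\bullet(M,B_sM').
\end{equation}
Let $\CC$ be the category of direct summands of the modules $\pi_*B$, for Soergel bimodules $B$. Its spaces $\Hom^0$ are finite-dimensional, so it is a Krull-Schmidt category. It is stable under $D$ and under the action of $B_s$.

If $\Omega W_J=\Omega$, then $\Gamma_\Omega B$ is the intersection of $B$ with the sum of the eigenspaces of $z$ for the eigenvalues in $\Omega\lambda$. So $\Gamma_\Omega$ is an additive functor on $\CC$. For $K\supset J$ the projection $W\to W^K$ preserves the order \cite[\S2.5]{BB}. Hence for $x\in W^K$ the preimages $\Omega$ of $\{x'\le x\}$ and $\Omega'$ of $\{x'<x\}$ are lower sets. We set $\gr^K_x=\Gamma_\Omega/\Gamma_{\Omega'}$. By Proposition~\ref{prop:S}~(i), $\gr^K_xM$ is $R$-free for $M\in\CC$. Define
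\[
\ch M=\sum_{y\in W^J}v^{\ell(y)}\grk(\gr^J_yM)\,m_y\in H^{J,q}.
\]
Since $\varphi(H_{yu})=v^{-\ell(u)}m_y$ for $u\in W_J$, the same proposition gives $\ch\pi_*B=\varphi(\ch B)$.

A filtration $0=B^{(0)}\subset\dots\subset B^{(n)}=B$ of $B\in\CF$ by graded subbimodules is called \emph{good} if its subquotients lie in $\CF$ and their characters add up to $\ch B$. The dimension count below follows the pattern of \cite{S} and \cite[\S3]{XZ}.

\begin{lemma}\label{lem:lift}
Let $B\in\CF$, and let $\{B^{(i)}\}$ be a good filtration of $B$.
\begin{itemize}
\item[\rm(i)] If $M=\pi_*(B_{s_1}\cdots B_{s_n})\sh{k}$, then
\[
\gdim\Hom^\bullet(M,\pi_*B)=(1-v^2)^{-r}\,(\overline{\ch M},\varphi(\ch B)).
\]
\item[\rm(ii)] For $M\in\CC$, every map $M\to\pi_*(B^{(i)}/B^{(i-1)})$ lifts to $\pi_*B^{(i)}$.
\item[\rm(iii)] For a lower set $\Omega$, the map $\Gamma_\Omega B^{(i)}\to\Gamma_\Omega(B^{(i)}/B^{(i-1)})$ is surjective.
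\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:adj}, Proposition~\ref{prop:S}~(ii) and the self-adjointness of $b_s$, statement (i) reduces to the case $M=\pi_*R$. Then $\Hom^\bullet(M,\pi_*B)=\Ker(z-\lambda)=\Gamma_{W_J}B$. Write $\ch B=\sum h_xH_x$. Since $W_J$ is a lower set, $\Gamma_{W_J}B$ is free of graded rank $\sum_{u\in W_J}v^{-\ell(u)}h_u=(m_e,\varphi(\ch B))$. This proves (i).

In (ii) we may assume that $M$ is as in (i). Let $\Phi$ be $\Hom^\bullet(M,\pi_*(-))$ or $\Gamma_\Omega$. It is left exact, so in each degree
\[
\dim\Phi(B)\le\textstyle\sum_i\dim\Phi(B^{(i)}/B^{(i-1)}),
\]
with equality only if all maps $\Phi(B^{(i)})\to\Phi(B^{(i)}/B^{(i-1)})$ are surjective in that degree. On $\CF$ the series $\gdim\Phi$ is an additive function of the character, by (i) and Proposition~\ref{prop:S}~(i). Hence equality holds.
\end{proof}

For $w\in W^J$ we have $\ch\pi_*B_w\in m_w+\sum_{y<w}\BZ[v,v^{-1}]m_y$. So in a decomposition of $\pi_*B_w$ into indecomposables exactly one summand has $\gr^J_w\ne0$. This is the module $L_w$ of the introduction.

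\begin{proposition}\label{prop:C}
\begin{itemize}
\item[\rm(i)] Every indecomposable object of $\CC$ is a shift of some $L_w$. The split Grothendieck group of $\CC$ is spanned by the modules $M$ of Lemma~{\rm\ref{lem:lift}~(i)}.
\item[\rm(ii)] $DL_w\cong L_w$, and $\ch L_w$ is bar-invariant.
\item[\rm(iii)] For $M,M'\in\CC$ and $x\in W$ we have $\ch(B_sM)=b_s\ch M$ and
\begin{equation}\label{eq:hom}
\gdim\Hom^\bullet(M,R_xM')=(1-v^2)^{-r}\,(\overline{\ch M},\,v^{\ell(x)}H_x\ch M').
\end{equation}
\item[\rm(iv)] For $M\in\CC$ and $y\in W^J$, the kernel of $z-y\lambda$ on $M$ is a direct summand of $M$ as an $R$-module.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $M$ be indecomposable, and choose $w$ maximal with $\gr^J_wM\neq0$. The set $\Omega=\{x\in W: x\not\ge w\}$ is a lower set and $\Omega W_J=\Omega$. For $M'\in\CC$ put $\tau M'=M'/\Gamma_\Omega M'$. For a Soergel bimodule $B$ the filtration $0\subset\Gamma_\Omega B\subset B$ is good. Hence $\tau M'$ is $R$-free, and every map from an object of $\CC$ to $\tau M'$ lifts to $M'$.

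On the non-zero modules $\tau M$ and $\tau L_w$ the operator $z$ acts as $w\lambda$, and $\tau L_w$ has rank one. So for some $k$ there are maps $\tau L_w\sh{k}\to\tau M\to\tau L_w\sh{k}$ of degree $0$ composing to the identity. Lift them to $L_w\sh{k}\to M\to L_w\sh{k}$. The composite is not nilpotent, hence is invertible, and $M\cong L_w\sh{k}$.

It follows that the classes of the $\pi_*B_w$ $(w\in W^J)$ are unitriangular with respect to those of the $L_w$. The class of $B_w$ is an integral combination of classes of shifted Bott-Samelson bimodules. This gives the second assertion.

(ii), (iii) The module $DL_w$ is an indecomposable summand of $\pi_*B_w$ in which the eigenvalue $w\lambda$ occurs, so $DL_w\cong L_w$. The identity $\ch DM=\overline{\ch M}$ and those of (iii) are additive in $M$ and $M'$. By (i) it suffices to check them on shifted Bott-Samelson modules. There they follow from self-duality, Proposition~\ref{prop:S}~(ii) and Lemma~\ref{lem:lift}~(i).

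(iv) We twist the support filtration, as in Gobet~\cite{G}. We may assume that $M=\pi_*B$ with $B$ Bott-Samelson. Then $B'=R_{y^{-1}}B$ lies in $\CF$, so $B'/\Gamma_{W_J}B'$ is free. Twisting back, $B/\Gamma_{yW_J}B$ is free, and $\Gamma_{yW_J}B=\Ker(z-y\lambda)$.
\end{proof}

\section{Characters and stalks}

Choose a basis $\xi_1,\dots,\xi_r$ of $V$ containing all the $-\alpha_s$, and let $\gamma_1,\dots,\gamma_r$ be the dual basis. For $N\ge1$ let $\mathfrak a_N\subset R$ be the ideal generated by $\xi_1^{N+1},\dots,\xi_r^{N+1}$.

\begin{lemma}\label{lem:key}
Let $J\neq S$, $w\in W^J$ and $N\ge1$. There exist a Lefschetz module $G$ for some cone $\CA$, and linearly independent $\sigma_1,\dots,\sigma_r,\mu\in\overline\CA$, with the following property. If $\xi_j$ acts as $\sigma_j$ and $z-\lambda$ acts as $\mu$, then a shift of $L_w/\mathfrak a_NL_w$ is a direct summand of the $R[z]$-module $G$.
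\end{lemma}

\begin{proof}
Let $\Sigma=\{t_{j,a}:1\le j\le r,\ 1\le a\le N\}$. Define a Coxeter system $(\tilde W,S\sqcup\Sigma)$ extending $(W,S)$ as follows. The elements of $\Sigma$ commute with each other. For $t=t_{j,a}$ and $s\in S$ we put $m_{st}=3$ if $\xi_j=-\alpha_s$, and $m_{st}=2$ otherwise. Thus $-2\cos(\pi/m_{st})=\gamma_j(\alpha_s)$.

Set $\tilde V=V\oplus\bigoplus_{t\in\Sigma}(\BR\alpha_t\oplus\BR\varpi_t)$. For $s\in S$, $t=t_{j,a}$ and $t'\in\Sigma$, extend $\alpha_s^\vee$ and define $\alpha_t^\vee$ by
\begin{gather*}
\alpha_s^\vee(\alpha_t)=\gamma_j(\alpha_s),\qquad \alpha_s^\vee(\varpi_t)=0,\\
\alpha_t^\vee|_V=\gamma_j,\qquad
\alpha_t^\vee(\alpha_{t'})=2\delta_{t,t'},\qquad
\alpha_t^\vee(\varpi_{t'})=\delta_{t,t'}.
\end{gather*}
Evaluating on the $\varpi_t$ and then on $V$ shows that the coroots are independent. So $\tilde V$ is a realization of $\tilde W$. We mark the objects attached to it with a tilde.

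Let $g$ be the product of all elements of $\Sigma$. By Proposition~\ref{prop:EW},
\[
G=\BR\otimes_{\tilde R}\tilde B_{gw}
\]
is a Lefschetz module for the cone $\CA$ of strictly dominant weights in $\tilde V$. The weights
\[
\sigma_j=\sum_{a=1}^N\varpi_{t_{j,a}},\qquad \mu=\lambda-\sum_{j=1}^r\gamma_j(\lambda)\sigma_j
\]
are linearly independent because $\lambda\ne0$. They are dominant; for $\mu$ this holds because $\alpha_s^\vee(\mu)=\alpha_s^\vee(\lambda)$ for $s\in S$ and $\alpha_t^\vee(\mu)=0$ for $t\in\Sigma$.

We now compute $G$. For $g'\le g$ and $w'\in W$ we have $H_{g'}H_{w'}=H_{g'w'}$. Hence the bar-invariant element $(\prod_{t\in\Sigma}b_t)b_w$ equals $b_{gw}$ by Proposition~\ref{prop:KL}. So $\tilde B_{gw}\cong(\prod_{t\in\Sigma}\tilde B_t)\tilde B_w$. The reflections in $\Sigma$ commute, so $\BR\otimes_{\tilde R}\prod_t\tilde B_t$ is, up to shift, the coinvariant algebra of the group they generate. This is
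\[
\Lambda=\BR[h_t:t\in\Sigma]/(h_t^2:t\in\Sigma),
\]
on which $\nu\in\tilde V$ acts as $\sum_t\alpha_t^\vee(\nu)h_t$.

The subspace $V$ has a complement in $\tilde V$ which contains the $\varpi_t$ and is fixed pointwise by $W$. Hence $\tilde B_w=\tilde R\otimes_RB_w$, and the left and right actions of $\varpi_t$ on it agree. Thus, up to shift,
\[
G\cong\Lambda\otimes_RB_w,
\]
where $R\to\Lambda$ sends $\xi_j$ to $\sum_ah_{t_{j,a}}$. Here $\varpi_t$ acts as $h_t$, and $V\subset\tilde V$ acts by right multiplication on $B_w$. So $\sigma_j$ and $\mu$ act as $\xi_j$ and $z-\lambda$ do on the $R[z]$-module $\Lambda\otimes_R\pi_*B_w$.

Let the group $(\mathfrak S_N)^r$ act on $\Lambda$ by permuting the indices $a$ for each $j$. The image of $\xi_j^k$ is $k!$ times the $k$-th elementary symmetric function of the $h_{t_{j,a}}$. So $R\to\Lambda$ has kernel $\mathfrak a_N$, and its image is the ring of invariants. By averaging, $R/\mathfrak a_N$ is a summand of the $R$-module $\Lambda$. Therefore $(R/\mathfrak a_N)\otimes_RL_w$ is a summand of $\Lambda\otimes_R\pi_*B_w$.
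\end{proof}

\begin{theorem}\label{thm:char}
For $w\in W^J$ we have $\ch L_w=c_w$. Moreover, $\BR\otimes_RL_w$ is a Lefschetz module with center $0$ for the cone $\BR_{>0}z$.
\end{theorem}

\begin{proof}
The case $J=S$ is trivial, so let $J\ne S$. Write $L=L_w$ and $L_{(N)}=L/\mathfrak a_NL$. As $L$ is free of finite rank,
\[
\End^\bullet_R(L_{(N)})=\End^\bullet_R(L)/\mathfrak a_N\End^\bullet_R(L).
\]
Fix $N$ so large that the denominator vanishes in degrees $\le2$. The $R[z]$-linear endomorphisms are the kernel of $f\mapsto zf-fz$, which has degree $2$. Hence
\[
\End^k(L)\cong\End^k(L_{(N)})\qquad\text{for all }k\le0.
\]
In particular $\End^0(L_{(N)})$ is local, and $L_{(N)}$ is indecomposable. By Lemma~\ref{lem:key} we may apply Proposition~\ref{prop:AHL} to it, with $U'$ spanned by $\sigma_1,\dots,\sigma_r,\mu$, so that $\Sym(U')\cong R[z]$. We find that $\End^k(L)=0$ for $k<0$, and that $\End^0(L)$ is a division algebra. Its action on the rank one module $\gr^J_wL$ is an algebra homomorphism to $\BR$, so $\End^0(L)=\BR$.

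Write $\ch L=m_w+\sum_{y<w}a_ym_y$. By Proposition~\ref{prop:C}~(ii) and \eqref{eq:hom},
\[
1+\sum_{y<w}a_y^2=(1-v^2)^r\gdim\End^\bullet(L)\in1+v\BZ[[v]].
\]
The $a_y$ have non-negative coefficients, so they lie in $v\BZ[v]$. Since $\ch L$ is bar-invariant, Proposition~\ref{prop:KL} gives $\ch L=c_w$.

By Proposition~\ref{prop:AHL}~(ii), $L_{(N)}$ is a Lefschetz module for the cone of positive combinations of $\xi_1,\dots,\xi_r,z-\lambda$. It is free over $R/\mathfrak a_N$, so dividing by $\Ker\xi_j$ lowers the exponent of $\xi_j$ in the ideal by one. Applying Proposition~\ref{prop:descent} $N$ times for each $j$, we conclude that $\BR\otimes_RL$ is a Lefschetz module. The cone acts on it by positive multiples of $z$, and the center is $0$ because $DL\cong L$.
\end{proof}

This proves Theorem~\ref{thm:A}~(iii). Since $(c_y,c_{y'})\in\delta_{y,y'}+v\BZ[v]$, formula \eqref{eq:hom} now gives
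\begin{equation}\label{eq:vanish}
\Hom^k(L_y,L_{y'})=0\ \ (k<0),\qquad \dim\Hom^0(L_y,L_{y'})=\delta_{y,y'}.
\end{equation}
The next corollary is Theorem~\ref{thm:A}~(i) together with Theorem~\ref{thm:B}~(ii).

\begin{corollary}
The stalk $L_w^y$ is free of graded rank $\sum_kP^{J,q}_{y,w,k}v^{2k-\ell(w)}$. If $y\le y'$ in $W^J$, then $P^{J,q}_{y,w,k}\ge P^{J,q}_{y',w,k}$ for all $k$.
\end{corollary}

\begin{proof}
Let $X_y=\Hom^\bullet(L_w,\pi_*R_y)$. This is the kernel of $z-y\lambda$ on $DL_w$, so it is a direct $R$-summand of $DL_w$ by Proposition~\ref{prop:C}~(iv). By \eqref{eq:hom},
\[
\grk X_y=v^{\ell(y)}(c_w,m_y)=\textstyle\sum_kP^{J,q}_{y,w,k}v^{\ell(w)-2k}.
\]
The dual map $L_w\to DX_y$ is surjective, and over $\BF$ it is the projection to the $y\lambda$-eigenspace. Hence $L_w^y\cong DX_y$, which proves the first claim.

For the second we may assume $\ell(y')=\ell(y)+1$, by the chain property of $W^J$ \cite[\S2.5]{BB}. Then $y'=ty$ for a reflection $t$, with root $\alpha$. The bimodule
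\[
B=\{(f,f')\in R_y\oplus R_{y'}:f-f'\in\alpha R\}
\]
has the subbimodule $\alpha R_y$ with quotient $R_{y'}$. So $B\in\CF$ and this filtration is good. By Lemma~\ref{lem:lift}~(ii), each element of $X_{y'}$ is congruent modulo $\alpha DL_w$ to an element of $X_y$. Thus $\BR\otimes_RX_{y'}\subset\BR\otimes_RX_y$ as subspaces of $\BR\otimes_RDL_w$, and we compare graded dimensions.
\end{proof}

\section{Filtrations and resolutions}

Fix $K$ with $J\subset K\subset S$. For $J=\emptyset$ the following is the main theorem of \cite{XZ}, up to duality and exchange of sides.

\begin{theorem}\label{thm:filt}
For $M\in\CC$ and $x\in W^K$, the module $M_x=R_{x^{-1}}\gr^K_xM$ is a direct sum of shifts of modules $L_u$ with $u\in W_K\cap W^J$. Moreover
\begin{equation}\label{eq:filt}
\ch M=\sum_{x\in W^K}v^{\ell(x)}H_x\ch M_x .
\end{equation}
In particular $P^{J,K}_{y,w}$ has non-negative coefficients.
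\end{theorem}

\begin{proof}
The first assertion passes to sums and summands, and the second is additive. So we may assume that $M=\pi_*B$ with $B$ Bott-Samelson.

We claim that $B$ has a good filtration whose subquotients are shifts of bimodules $R_{x'}B'$, where $x'\in W^K$ and $B'$ is a Bott-Samelson bimodule for a word in $K$. By induction on the length of the word of $B$, it suffices to find such a filtration of $B_sR_{x'}B'$. If $sx'\notin W^K$, then $sx'=x't$ with $t\in K$, and $B_sR_{x'}B'\cong R_{x'}B_tB'$. Otherwise we may assume $x'<sx'$, because $B_sR_{x'}\cong B_sR_{sx'}$. Then \eqref{eq:ses} gives
\begin{equation}\label{eq:step}
0\to R_{x'}B'\sh{1}\to B_sR_{x'}B'\to R_{sx'}B'\sh{-1}\to0 .
\end{equation}
This filtration is good, by Proposition~\ref{prop:S}~(ii) and $b_sH_{x'}=vH_{x'}+H_{sx'}$. The claim follows.

By Lemma~\ref{lem:lift}~(iii), $\gr^K_xB$ inherits a filtration whose subquotients are those with $x'=x$. Put $B''=R_{x^{-1}}\gr^K_xB$. Since $\ell(xu)=\ell(x)+\ell(u)$ for $u\in W_K$, we have $B''\in\CF$ and $\ch\gr^K_xB=v^{\ell(x)}H_x\ch B''$. So $B''$ has a good filtration whose subquotients are shifted Bott-Samelson bimodules for words in $K$. By Lemma~\ref{lem:lift}~(ii), applied to their identity maps, this filtration splits after applying $\pi_*$.

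Hence $M_x=\pi_*B''$ lies in $\CC$, and its eigenvalues lie in $W_K\lambda$. This proves the first assertion, and summing characters over $x$ gives \eqref{eq:filt}. For the last assertion take $M=L_w$ and use Theorem~\ref{thm:char}.
\end{proof}

For $w=xu$ with $x\in W^K$ and $u\in W_K\cap W^J$, set $N_w=R_xL_u\sh{-\ell(x)}$. When $K=J$ this is $(R[z]/(z-w\lambda))\sh{-\ell(w)}$. The next proof adapts the argument for the linearity of Rouquier complexes in \cite[\S6]{EW1}; see also \cite{Pa} and \cite{GXZ}.

\begin{theorem}\label{thm:res}
The module $N_w$ has a finite resolution $\cdots\to F_1\to F_0\to N_w\to0$ with
\[
F_i\cong\bigoplus_{\ell(w)-\ell(y)-2k=i}L_y\sh{i}^{\oplus Q^{J,K}_{y,w,k}}.
\]
All coefficients of $Q^{J,K}_{y,w}$ are non-negative.
\end{theorem}

\begin{proof}
We use bounded complexes with homological indexing. For a complex $X$ let $\CE_sX$ be the cone of the map $X\sh{1}\to B_sX$ given by \eqref{eq:ses}. Choose a reduced word $x=s_1\cdots s_n$ and set $Z=\CE_{s_1}\cdots\CE_{s_n}L_u$. This is a complex in $\CC$, and
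\begin{equation}\label{eq:euler}
\textstyle\sum_i(-1)^i\ch Z_i=(b_{s_1}-v)\cdots(b_{s_n}-v)c_u=H_xc_u.
\end{equation}

\emph{Step 1.} Call a map of complexes a $\CC$-equivalence if it is a quasi-isomorphism and remains one after applying $\Hom^\bullet(M,-)$ for every $M\in\CC$. By \eqref{eq:adj} and the exactness of tensoring with $B_s$, the functor $\CE_s$ preserves $\CC$-equivalences. Let $x'<sx'$ in $W^K$. Lemma~\ref{lem:lift}~(ii) applies to \eqref{eq:step}. Passing to a summand $L_u$ of a suitable $\pi_*B'$, we see that $\CE_sN_{x'u}\to N_{sx'u}$ is a $\CC$-equivalence. By induction on $n$ there is a $\CC$-equivalence $Z\to N_w$.

\emph{Step 2.} Consider the complexes $F$ in $\CC$ such that $F_i=0$ for $i<0$ and every summand $L_y\sh{k}$ of $F_i$ has $k\le i$. Let $\CP$ be the class of complexes homotopy equivalent to one of these. It is closed under extensions in the homotopy category. We claim that $\CE_s$ preserves $\CP$. Filtering $F$ by its terms, it suffices to show that $\CE_sL_y\in\CP$.

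If $\epsilon=0$ in \eqref{eq:bc}, then $B_sL_y$ is a sum of unshifted modules $L_{y'}$, and we are done. If $\epsilon=1$, then $L_y\sh{1}\oplus L_y\sh{-1}$ is a summand of $B_sL_y$. It is the whole of it, because the ranks agree. The component $L_y\sh{1}\to L_y\sh{1}$ of the differential is a scalar. If it were zero, $L_y\sh{1}$ would be a summand of the cokernel $R_sL_y\sh{-1}$, which is impossible by comparing graded ranks. So $\CE_sL_y$ is homotopy equivalent to $L_y\sh{-1}$ in degree $0$. This proves the claim, and hence $Z\in\CP$.

\emph{Step 3.} Choose $F$ homotopy equivalent to $Z$ as in Step 2, and decompose its terms into indecomposables. After removing contractible summands, no component of the differential is an isomorphism. By Step 1 the augmented complex $F\to N_w$ is exact, and it stays exact under $\Hom^0(M,-)$ for $M\in\CC$.

Let $M=L_y\sh{k}$ be one of the summands of $F_i$. The differential (the augmentation if $i=0$) does not vanish on $M$. Otherwise the inclusion of $M$ would factor through $F_{i+1}$, and some component of $F_{i+1}\to M$ would be an isomorphism, since $\End^0(M)=\BR$.

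If $i=0$, this gives $\Hom^k(L_y,N_w)\neq0$. Then $k\ge0$ by \eqref{eq:hom}, because $(c_y,H_xc_u)\in\BZ[v]$. If $i>0$, there is a non-zero non-invertible map from $M$ to a summand $L_{y'}\sh{k'}$ of $F_{i-1}$, so $k>k'$ by \eqref{eq:vanish}. By induction $k\ge i$, and therefore $k=i$.

Thus $F_i$ is a sum of modules $L_y\sh{i}$, say with multiplicities $n_{y,i}$. By \eqref{eq:euler} and \eqref{eq:hybrid},
\[
\sum_{y,i}n_{y,i}(-v)^ic_y=H_xc_u=\sum_{y,k}Q^{J,K}_{y,w,k}(-v)^{\ell(w)-\ell(y)-2k}c_y .
\]
Comparing coefficients proves both assertions.
\end{proof}

The case $K=J$ is Theorem~\ref{thm:A}~(ii). Theorems~\ref{thm:filt} and~\ref{thm:res}, together with \eqref{eq:four}, give Theorem~\ref{thm:B}~(i).

To obtain unimodality we enlarge the group once more. The argument is a combinatorial form of the classical link between hard Lefschetz and the decomposition theorem for a cone. Put $[k]=(v^k-v^{-k})/(v-v^{-1})$. For $I\subset S$ denote the normalized bases of $H^{I,q}$ by $m^I_x$ and $c^I_x$.

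\begin{corollary}\label{cor:uni}
Let $I\subset S$ and $w\in W^J$ be such that $T_sc_w=qc_w$ for all $s\in I$. Let $f:H^{I,q}\to H^{J,q}$ be the $H$-linear map with $f(m^I_e)=c_w$. Then for $x\in W^I$ we have
\[
f(c^I_x)=\sum_{y\in W^J,\ k\ge0}n_{y,k}\,[k+1]\,c_y
\]
with non-negative integers $n_{y,k}$.
\end{corollary}

\begin{proof}
Since $f$ commutes with the involutions, such an expansion exists with $n_{y,k}\in\BZ$. Let $\hat W$ be obtained from $W$ by adjoining a generator $t$, with $m_{st}=2$ for $s\in I$ and $m_{st}=\infty$ for $s\in S\setminus I$. We regard $H^{J,q}$ as a subspace of the spherical module $\hat H^{J,q}$ of $(\hat W,J)$.

For $x'\in W^I$ we have $x't\in\hat W^S$. Indeed, the root $x't(\alpha_s)$ equals $x'(\alpha_s)>0$ if $s\in I$, and it has $\alpha_t$-coefficient $2$ if $s\in S\setminus I$.

The element $b_tc_w$ is bar-invariant, and each $T_s$ with $s\in I$ multiplies it by $q$. So there is an $H$-linear map $\hat f:H^{I,q}\to\hat H^{J,q}$ with $\hat f(m^I_e)=b_tc_w$, and it commutes with the involutions. Write $c^I_x=\sum_{x'}p_{x'}m^I_{x'}$. From $b_t=H_t+v$ and $v[k+1]=v^{k+1}+[k]$ we get
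\[
\hat f(c^I_x)-\sum_{y,k}n_{y,k}[k]\,c_y
=\sum_{x'\in W^I}p_{x'}H_{x't}\,c_w+\sum_{y,k}n_{y,k}v^{k+1}c_y .
\]
The left side is bar-invariant. The right side lies in $m_{xtw}+\sum_{y\in\hat W^J} v\BZ[v]m_y$. So both equal $c_{xtw}$. The right side is then the expansion of $c_{xtw}$ in the normalized induced basis for $\hat W$ and the pair $J\subset S$. Its coefficients are non-negative by Theorem~\ref{thm:filt}, so $n_{y,k}\ge0$.
\end{proof}

Theorem~\ref{thm:B}~(iii) consists of two cases of Corollary~\ref{cor:uni}: the case $I=\emptyset$, and the case $I\subset J$, $w=e$.

\end{document}
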